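\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Reflecting Brownian motion and the Neumann problem in parabolic
Lipschitz domains: existence and non-existence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study normally reflecting Brownian motion above a graph which is Lipschitz
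in space, with constant $\ell$, and H\"older continuous of order $1/2$ in time.
We first observe that for $\ell<1$ the process exists and solutions of the
Neumann problem for the heat equation obey a boundary H\"older estimate. We then
show that both statements fail for every $\ell>1$, even for graphs of
Lewis--Murray type with arbitrarily small H\"older constant. We construct such a
graph, smooth at each fixed time, above which the Skorokhod equation has no weak
solution. We also construct a smooth graph above which the process explodes, and
a graph with a single corner for which uniqueness in law and the Feller property
fail.
\end{abstract}

\section{Introduction}

Let $d\ge2$, $\ell,\kappa>0$, and let $\GG(\ell,\kappa)$ be the class of functions
$\varphi:\R\times\R^{d-1}\to\R$ such that
\[
|\varphi(t,x)-\varphi(s,x')|\le\ell|x-x'|+\kappa|t-s|^{1/2}.
\]
Each $\varphi\in\GG(\ell,\kappa)$ determines a moving domain
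$D_t=\{(x,y)\in\R^d:y>\varphi(t,x)\}$, called a parabolic Lipschitz, or
Lip$(1,1/2)$, domain. This paper is concerned with the Skorokhod equation
\begin{equation}\label{eq:sk}
Z_t=z+B_t+\int_s^t\bn(r,Z_r)\,dL_r,\qquad Z_t\in\overline D_t,
\end{equation}
in which $B$ is a Brownian motion, $\bn(t,\cdot)$ is the inward unit normal to
$D_t$, and $L$ increases only when $Z_t\in\partial D_t$. For smooth bounded data
the Feynman--Kac functional $v(s,z)=E_{s,z}f(Z_T)$ solves the Neumann problem
\begin{equation}\label{eq:neu}
\LL v:=\partial_tv+\tfrac12\Delta v=0\ \text{ in }D_t,\qquad
\partial_\bn v=0\ \text{ on }\partial D_t,\qquad v(T)=f.
\end{equation}

In a bounded Lipschitz domain which does not move, Bass and Hsu
\cite{BH1,BH2} showed that \eqref{eq:sk} is solved, from every starting point, by
a conservative strong Feller process. The size of the Lipschitz constant plays no
role there. The class $\GG(\ell,\kappa)$ is the counterpart of Lipschitz graphs
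under Brownian scaling, and we ask whether reflecting Brownian motion still exists
in this class and whether $v$ is still continuous up to the boundary.

The earlier work on moving domains is of two kinds. On the probabilistic side,
Burdzy, Chen and Sylvester \cite{BCS} constructed the process in $C^3$ domains,
and showed that in dimension one almost no regularity is needed. Smooth domains
are also treated in \cite{CGK}. Nystr\"om and \"Onskog \cite{NO} obtained weak
solutions in non-smooth domains satisfying, among other things, a uniform exterior
sphere condition. Lundstr\"om and \"Onskog \cite{LO} allow Lipschitz sections, but
require a $C^{1,2}$ direction of reflection, so that normal reflection on a rough
boundary is excluded. On the analytic side, one usually adds the condition of Lewis
and Murray \cite{LM} that the half-order time derivative of $\varphi(\cdot,x)$
belongs to BMO, uniformly in $x$. By \cite{St} it may be written as
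\begin{equation}\label{eq:LM}
[\varphi]_*^2:=\sup_{x}\sup_{I}\frac1{|I|}\int_I\int_I
\frac{|\varphi(t,x)-\varphi(s,x)|^2}{|t-s|^2}\,ds\,dt<\infty,
\end{equation}
where $I$ runs over bounded intervals. Under \eqref{eq:LM} the $L^p$ Dirichlet
problem is solvable for some finite $p$. For the Neumann problem, Hofmann and
Lewis \cite{HL1,HL2} developed an $L^p$ theory in which $\ell$ is arbitrary but
the BMO norm is small. As far as we know, both questions above have remained open
for general parabolic Lipschitz domains, and also for general Lewis--Murray domains.

We show that the answer to both is negative, and that the critical value of $\ell$
is $1$. In Section \ref{sec3} we check that for $\ell<1$ and any $\kappa$ equation
\eqref{eq:sk} has a global weak solution (with the normal replaced by a cone of
normals where it is discontinuous), and that \eqref{eq:neu} admits a H\"older
estimate. This part is elementary and serves to show that the threshold is sharp.
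Estimates of this type for oblique derivative problems go back to
Lieberman; see \cite{Li1,Li2}.

Our main results are proved in Section \ref{sec5}. For every $\ell>1$ and
$\kappa>0$ we construct three graphs $\varphi\in\GG(\ell,\kappa)$ satisfying
\eqref{eq:LM}. The first is $C^\infty$, and the solution of \eqref{eq:sk} reaches
infinity in finite time with positive probability (Theorem \ref{th:expl}). For
the second, each $D_t$ is $C^\infty$, but \eqref{eq:sk} has no weak solution
starting at time $0$, on any time interval (Theorem \ref{th:nonex}). This example
is local, so it can be placed in a bounded domain. The third is $C^\infty$ except
for one fixed corner. At that corner $v$ is discontinuous and \eqref{eq:sk} has
solutions with different laws (Theorem \ref{th:corner}). We do not decide the case
$\ell=1$, and we do not study uniqueness for $\ell<1$.

The examples rest on the following observation. A wall hits the particle more often
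while rising than while falling. Therefore a small wave travelling along the wall
drags the particle with it, and at larger scales the reflection looks oblique. Waves
on many scales can make it almost tangential, provided that the normal is free to
turn through more than a right angle, that is, provided that $\ell>1$. In Section
\ref{sec4} we turn this into a construction of subsolutions of \eqref{eq:neu}.
The method of adding corrugations one scale at a time is that of Nash \cite{Na}.
Lacunary moving boundaries were used by Kaufman and Wu \cite{KW} to produce singular
caloric measures. That almost tangential oblique reflection produces fast motion
along the boundary is known from \cite{BM,BCMR}.

\section{Preliminaries}\label{sec2}

We write $z=(x,y)$, $Z=(X,Y)$ and $B=(B',B^d)$. For $\varphi\in\GG(\ell,\kappa)$
let $\partial_\delta\varphi(t,x)$ be the closed convex hull of all gradients
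$\nabla_x\varphi(t',x')$ which exist at points with $|(t',x')-(t,x)|<\delta$, and let
$\partial\varphi(t,x)=\bigcap_{\delta>0}\partial_\delta\varphi(t,x)$.

\begin{definition}
Let $z\in\overline D_s$. A continuous adapted process $Z$ on a filtered probability
space is a \emph{reflecting Brownian motion} (RBM) above $\varphi$ starting from
$(s,z)$ if $Z_t\in\overline D_t$ and
\begin{equation}\label{eq:def}
Z_t=z+B_t+\int_s^t(-p_r,1)\,dK_r,\qquad t\ge s.
\end{equation}
Here $B$ is an $(\FF_t)$-Brownian motion with $B_s=0$, $K$ is continuous, adapted and
non-decreasing with $K_s=0$, $p$ is measurable, and $Z_r\in\partial D_r$,
$p_r\in\partial\varphi(r,X_r)$ for $dK$-a.e.\ $r$. If these conditions are imposed only
for $t\le\tau$, where $\tau$ is a stopping time, we speak of an RBM up to $\tau$.
\end{definition}

Every weak solution of \eqref{eq:sk} is an RBM, and the two notions agree where
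$\varphi$ is smooth in $(t,x)$. If $\varphi$ is smooth, then by \cite{BCS} (or
\cite{LO}) and localization there is a pathwise unique RBM up to the exit time from
any ball. It is a strong Markov process, and we denote its law by $P_{s,z}$. The limit
$\zeta$ of these exit times is the explosion time. If moreover the derivatives of
$\varphi$ of orders one and two are bounded on bounded time intervals, then
$\zeta=\infty$ and
\begin{equation}\label{eq:small}
E_{s,z}\sup_{s\le t\le s+\delta}|Z_t-z|^2\le C\delta,\qquad \delta\le1,
\end{equation}
uniformly in $z$ and locally uniformly in $s$. Indeed, $Y-\varphi(\cdot,X)$ is the
Skorokhod reflection at $0$ of an It\^o process with bounded coefficients, and its
reflection term is $\int(1+|\nabla_x\varphi|^2)\,dK\ge K$.

Suppose that in some region of time-space $\varphi$ and $u$ are smooth, $\LL u\ge F$ in
$\overline D_t$ and $\partial_\bn u\ge0$ on $\partial D_t$. By It\^o's formula,
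\begin{equation}\label{eq:ito}
u(t,Z_t)-\int^tF(r,Z_r)\,dr\quad\text{is a local submartingale}
\end{equation}
while the time-space process $(t,Z_t)$ stays in that region.

\begin{lemma}\label{lm:closed}
Let $\varphi_n,\varphi\in\GG(\ell,\kappa)$. Assume that $\varphi_n\to\varphi$
uniformly and $\partial\varphi_n\subset\partial_{1/n}\varphi$. Let $Z^n$ be an RBM
above $\varphi_n$ starting from $(s,z_n)$, where $z_n\to z$. Then every weak limit
point of the laws of $Z^n$ on $C([s,\infty);\R^d)$ is the law of an RBM above
$\varphi$ starting from $(s,z)$.
\end{lemma}

\begin{proof}
We have $K^n=Y^n-y_n-B^{n,d}$. Passing to a subsequence and using Skorokhod's
representation we may thus assume that $(Z^n,B^n,K^n)\to(Z,B,K)$ locally uniformly,
a.s. Then $B$ is a Brownian motion in the filtration of $(Z,B)$, $Z_t\in\overline D_t$,
and $K$ is constant near every $t$ with $Z_t\in D_t$. Put $V=x+B'-X$ and fix
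$t,\delta$. For $t'<t''$ close to $t$,
\[
V_{t''}-V_{t'}\in(K_{t''}-K_{t'})\,\partial_\delta\varphi(t,X_t),
\]
because the same inclusion holds for $V^n,K^n$ when $n$ is large. Hence $dV=p\,dK$,
and $p_t\in\partial\varphi(t,X_t)$ for $dK$-a.e.\ $t$ by differentiation of measures.
\end{proof}

\section{Graphs with Lipschitz constant less than one}\label{sec3}

\begin{theorem}\label{th:ex}
Let $\ell<1$ and $\varphi\in\GG(\ell,\kappa)$. For every $s\in\R$ and
$z\in\overline D_s$ there is an RBM above $\varphi$ starting from $(s,z)$. Every RBM
above $\varphi$ satisfies
\begin{equation}\label{eq:K}
(1-\ell^2)(K_{t''}-K_{t'})\le2\sup_{t'\le t\le t''}|B_t-B_{t'}|+\kappa(t''-t')^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
If $K_{t''}>K_{t'}$, let $t$ be the last time in $[t',t'']$ at which
$Z_t\in\partial D_t$. Then $K_t=K_{t''}$ and
\[
Y_t=\varphi(t,X_t)\le Y_{t'}+\ell\big(|B'_t-B'_{t'}|+\ell(K_t-K_{t'})\big)
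+\kappa(t-t')^{1/2}.
\]
Since $Y_t-Y_{t'}=B^d_t-B^d_{t'}+K_t-K_{t'}$, this gives \eqref{eq:K}. Let $\varphi_n$
be mollifications of $\varphi$ on scale $1/n$, and let $z_n\to z$ lie above the graph of
$\varphi_n(s,\cdot)$. By \eqref{eq:K} the RBMs above $\varphi_n$ starting from
$(s,z_n)$ are tight, and Lemma \ref{lm:closed} applies.
\end{proof}

For $z_0\in\overline D_{t_0}$ put
$Q_R=\{(t,z):0\le t-t_0\le R^2,\ |z-z_0|\le R,\ z\in\overline D_t\}$.

\begin{theorem}\label{th:hol}
Let $\ell<1$ and let $\varphi\in\GG(\ell,\kappa)$ be smooth. If $v\in C^{1,2}(Q_R)$,
$\LL v=0$ in $Q_R$ and $\partial_\bn v=0$ on the part of the graph lying in $Q_R$, then
\[
\osc_{Q_\rho}v\le C(\rho/R)^\alpha\osc_{Q_R}v,\qquad 0<\rho<R,
\]
where $C,\alpha>0$ depend only on $d,\ell,\kappa$.
\end{theorem}

\begin{proof}
Let $(t_0,z_0)=(0,0)$ and start $Z$ from $(s,z)\in Q_1$. With probability at least
$c(d,\kappa)>0$ we have $\sup_{[s,s+1]}|B|\le2\kappa+4$ and
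$B^d_{s+1}-|B'_{s+1}|\ge2\kappa+1$. On this event $|Z|\le C_1=C_1(\ell,\kappa)$ on
$[s,s+1]$ by \eqref{eq:K}, and for $t\in[s+1,3]$ and all $x'$,
\[
\varphi(t,X_{s+1}+x')\le Y_s+|B'_{s+1}|+K_{s+1}+|x'|+2\kappa\le Y_{s+1}+|x'|-1 .
\]
So for such $t$ the domain $D_t$ contains the cone $Z_{s+1}+\{y>|x|-1\}$. Put
$R_0=2C_1+5$. The intersection of the cone with $\{|z|<R_0\}$ is convex, and it
contains the balls of radius $1/2$ about $Z_{s+1}$ and of radius $2$ about
$(0,2C_1+3)$. In this set $Z$ is a free Brownian motion. Hence the law of $Z_3$ on
the event $\{\sup_{[s,3]}|Z|<R_0\}$ dominates $c\,dz$ on the unit ball about
$(0,2C_1+3)$, with $c=c(d,\ell,\kappa)>0$. By \eqref{eq:ito}, the infimum over $Q_1$ of a
non-negative solution in $Q_{R_0}$ is at least $c$ times its integral over that ball at
time $3$. Applying this to $v-\inf_{Q_{R_0}}v$ and $\sup_{Q_{R_0}}v-v$ and adding, we
get $\osc_{Q_1}v\le(1-c')\osc_{Q_{R_0}}v$. The class $\GG(\ell,\kappa)$ is invariant
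under parabolic scaling, so the theorem follows by iteration.
\end{proof}

\section{Subsolutions above oscillating graphs}\label{sec4}

From now on $d=2$. In this section we fix an open set $W\subset\R^2$ of points $(t,x)$,
continuous functions $\varrho:W\to(0,\infty)$ and $F:W\times\R\to\R$, and a function
$u_0\in C^\infty(W\times\R)$ such that
\begin{equation}\label{eq:u0}
\LL u_0>F\ \text{ on }W\times\R,\qquad
(\partial_xu_0+\partial_yu_0)(t,x,x)>0\ \text{ for }(t,x)\in W.
\end{equation}
Thus $u_0$ increases along the line $y=x$. Nothing is assumed about its normal
derivative. We will make that derivative positive by a uniformly small change of
$u_0$ and of the line.

\begin{definition}
A pair $\varphi\in C^\infty(W)$, $u\in C^\infty(W\times\R)$ is \emph{admissible} if
for all $(t,x)\in W$:
\begin{enumerate}
\item[(a)] $x-\varrho<\varphi<x$, and $u=u_0$ for $y\ge x$;
\item[(b)] $\LL u>F$ and $|u-u_0|<\varrho$ for $y\ge\varphi(t,x)$;
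\item[(c)] $\partial_xu+\partial_x\varphi\,\partial_yu>0$ for $y=\varphi(t,x)$.
\end{enumerate}
\end{definition}

For an admissible pair put $\sigma=\arctan\partial_x\varphi$,
$\be=(\cos\sigma,\sin\sigma)$, $\bn=(-\sin\sigma,\cos\sigma)$, and define smooth
functions $\gamma>0$ and $q$ on $W$ by
\[
\nabla u(t,x,\varphi(t,x))=\gamma\,(\be+q\,\bn).
\]
Our goal is $q>0$.

\subsection{Waves and pulses}

\begin{lemma}\label{lm:H}
There are $A_0\in(0,1)$ and smooth functions $c(a)$, $H(\theta,a)$, defined for
$|a|<2A_0$ and $2\pi$-periodic in $\theta$, such that, with $H'=\partial_\theta H$,
\begin{equation}\label{eq:H}
H'=ae^{-H}\cos(\theta+H)+c(a),
\end{equation}
and $|H|,|H'|\le2a$, $a^2/4\le c(a)\le a^2$ for $0\le a\le A_0$.
\end{lemma}

\begin{proof}
Solve \eqref{eq:H} with $H(0)=0$, treating $c$ as a parameter. For $a=0$ we have
$H(2\pi)=2\pi c$. By the implicit function theorem there is a smooth $c(a)$ with
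$c(0)=0$ for which $H(2\pi)=0$, and then $H$ is periodic. Clearly $H=O(a)$. Averaging
\eqref{eq:H} over a period gives $c=O(a^2)$, whence $H=a\sin\theta+O(a^2)$ in $C^1$.
Consequently
\[
e^{-H}\cos(\theta+H)=\cos\theta-a\sin\theta(\cos\theta+\sin\theta)+O(a^2),
\]
and averaging once more gives $c(a)=a^2/2+O(a^3)$.
\end{proof}

In the next lemma, and only there, $O(r)$ is uniform on $W$ with a constant which may
depend on all the data other than $r$.

\begin{lemma}\label{lm:step}
For every $D_0\ge1$ there is $C_0\ge1$ with the following property. Let $(\varphi,u)$ be
admissible, $|\partial_x\varphi|\le2$, and let $V\subset W$ be open. In each of the two
cases below, for all sufficiently small $r>0$ there is an admissible pair
$(\tilde\varphi,\tilde u)$ which equals $(\varphi,u)$ for $(t,x)$ outside a compact
subset of $V$ and has the stated properties.
\begin{enumerate}
\item[\rm(i)] {\rm(Wave.)} Let $Q\ge1$, $0<\eps\le1/(C_0Q)$, $0<A\le A_0$,
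$a\in C_c^\infty(V)$ with $0\le a\le A$, and $D\in C^\infty(W)$. Assume that $|q|\le Q$ and
$|D|\le D_0$ on $\supp a$. Then $\psi=\tilde\varphi-\varphi$ is supported in $\supp a$,
\begin{equation}\label{eq:psi}
|\psi|\le5Ar,\qquad|\partial_t\psi|\le5A/r,
\end{equation}
and $\tilde q=q+O(r)$ off $\supp a$. On $\supp a$ we have
$|\tilde\sigma-\sigma|\le C_0\eps$ and
\begin{equation}\label{eq:gain}
\Big|\tilde q-q-(1+q^2)\big((D-1)(\tilde\sigma-\sigma)+D\eps c(a)\cos\sigma\big)\Big|
\le C_0\eps^2Q^3 .
\end{equation}
\item[\rm(ii)] {\rm(Pulse.)} Let $b\in C_c^\infty(V)$ and let $\Pi$ be a real
trigonometric polynomial with mean zero. Then $\tilde\varphi=\varphi$ and
$\tilde q=q+b\,\Pi(t/r^2)+O(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the two cases together. In (i) put
\[
\Pi(\theta)=\cos\theta,\qquad b=-(1+q^2)D\eps a\cos\sigma,
\]
and in (ii) put $\eps=0$, $a=0$. Write $\Pi(\theta)=\re\sum_{j=1}^N\pi_je^{ij\theta}$ and
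$m=\partial_x\varphi$. Note that $\cos\sigma\ge1/\sqrt5$. Let $\lambda_j$ be the root of
\begin{equation}\label{eq:disp}
2ij+(m\lambda-ij\eps)^2+\lambda^2=0
\end{equation}
with $\lambda_j=(1-i)\sqrt j\cos\sigma+O(\eps)$. If $C_0$ is large, it depends smoothly on
$m$ and $\re\lambda_j\ge1/3$. Set
\[
\theta=\frac t{r^2}-\frac{\eps x}r,\qquad\xi=\frac{y-\varphi(t,x)}r,\qquad
U=-\gamma b\cos\sigma\,\re\sum_j\frac{\pi_j}{\lambda_j}e^{ij\theta-\lambda_j\xi}.
\]
Choose $\chi_1\in C_c^\infty(V)$ with $\chi_1\ge0$ and $\chi_1=1$ on $\supp a\cup\supp b$.
Choose $\delta>0$ with $\varphi+2\delta<x$ on $\supp\chi_1$, and a smooth $\chi_2$ equal to
$1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. With a constant $M$ to be fixed, define
\[
\tilde\varphi=\varphi+\frac{rH(\theta,a)}{\cos\sigma},\qquad
\tilde u=u+\chi_2(y-\varphi)\big(rU+Mr^2\chi_1e^{-\xi/10}\big).
\]
For small $r$, condition (a) and \eqref{eq:psi} are clear, and $\xi\ge-5$ whenever
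$y\ge\tilde\varphi$.

In $\LL(rU)$ the terms of order $1/r$ cancel by \eqref{eq:disp}. Hence
$|\LL(rU)|\le M'\chi_1e^{-\xi/10}$ for $\xi\ge-5$, with $M'$ independent of $r\le1$. Also
\[
\LL(r^2\chi_1e^{-\xi/10})=\Big(\frac{1+m^2}{200}\chi_1+O(r)\Big)e^{-\xi/10}.
\]
Take $M=200M'$. The terms containing derivatives of $\chi_2$ are exponentially small in $1/r$,
so $\LL\tilde u\ge\LL u-O(r)$ and $\tilde u=u+O(r)$ for $\xi\ge-5$. For small $r$ the
inequalities in (b) hold for $u$ with a margin independent of $r$ on the compact set
$\{(t,x)\in\supp\chi_1,\ -5r\le y-\varphi\le2\delta\}$. Therefore the new pair satisfies (b).

On the new graph $\xi=H/\cos\sigma$, and
\[
\nabla\tilde u=\gamma(\be+q\bn)+\gamma b\,\re\sum_j\pi_j
\Big(\bn+\Big(\frac{ij\eps\cos\sigma}{\lambda_j},0\Big)\Big)e^{ij\theta-\lambda_j\xi}+O(r).
\]
This proves (c) and the formula for $\tilde q$ in case (ii), and off $\supp a$ in case (i).

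It remains to consider points of $\supp a$ in case (i). Take $r$ so small that the terms $O(r)$,
also after division by $\gamma$, are at most $\eps^2$. The implied constants below depend only on
$D_0$. Put $w=e^{-H}\cos(\theta+H)$ and $\vartheta=\tilde\sigma-\sigma$. Since
$\partial_x\tilde\varphi=m-\eps H'/\cos\sigma+O(\eps^2)$ and $b=O(\eps Q^2)$, we have
\[
\vartheta=-\eps H'\cos\sigma+O(\eps^2),\qquad
\nabla\tilde u/\gamma=\be+(q+bw)\bn+O(\eps^2Q^2).
\]
The frame $(\tilde\be,\tilde\bn)$ is $(\be,\bn)$ rotated by $\vartheta$. Thus
\[
\tilde\gamma/\gamma=1+q\vartheta+O(\eps^2Q^2),\qquad
\tilde\gamma\tilde q/\gamma=q+bw-\vartheta+O(\eps^2Q^2).
\]
If $C_0$ is large, then $\tilde\gamma\ge\gamma/2$, which gives (c), and
\[
\tilde q=q+bw-(1+q^2)\vartheta+O(\eps^2Q^3).
\]
By \eqref{eq:H}, $aw=H'-c(a)$, so
$bw=(1+q^2)D(\vartheta+\eps c(a)\cos\sigma)+O(\eps^2Q^2)$. This yields \eqref{eq:gain}.
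\end{proof}

\subsection{The iteration}

\begin{theorem}\label{th:main}
Let $\ell>1$, $\kappa>0$, and assume \eqref{eq:u0}. There are $\varphi\in\GG(\ell,\kappa)$ and $u$
such that $\varphi(t,x)=x$ off $W$, the pair $(\varphi|_W,u)$ is admissible,
\[
\partial_\bn u(t,x,\varphi(t,x))>0\quad\text{for }(t,x)\in W,
\]
and $[\varphi]_*$ is bounded by a constant depending only on $\ell$ and $\kappa$.
\end{theorem}

\begin{proof}
We may assume that $\ell\le2$. Define $\eta>0$ by $\arctan\ell=\pi/4+5\eta$. Choose a smooth
$g:\R\to[0,\pi/2]$ such that
\[
g(\sigma)=\tfrac\pi2\ \text{ if }|\sigma-\tfrac\pi4|\le\eta,\qquad
g(\sigma)=0\ \text{ if }|\sigma|\ge\tfrac\pi4+2\eta,\qquad d_0:=1-\sup g'>0 .
\]
This is possible because $g$ has to rise by $\pi/2$ on an interval of length $\pi/2+\eta$. Let
$C_0$ be the constant of Lemma \ref{lm:step} for $D_0=1+\sup|g'|$, and put
\begin{gather*}
A=\min(A_0,\kappa/80),\qquad c_1=A^2/3072,\qquad C_1=256C_0+5,\\
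\eps_0=c_1/C_1,\qquad\Lambda=(1-c_1\eps_0)^{-1}\in(1,2),\qquad L_*=4C_0/(c_1\eta).
\end{gather*}
Fix a trigonometric polynomial $\Pi$ with mean zero, and $\theta_0\in(0,\pi)$, such that
$\Pi\ge-\eps_0^2$ everywhere and $\Pi\ge8$ on $[-\theta_0,\theta_0]$. One can take
$\Pi=\eps_0^2(F_N-1)$, where $F_N$ is a Fej\'er kernel of high order.

\smallskip
\emph{Step 1. The initial pair.} Let $\psi_0>0$ be a locally finite sum of non-negative
functions from $C_c^\infty(W)$ whose $C^1$ norms add up to at most $\min(\kappa,\eta)/2$. If
the summands are small enough, then $(x-\psi_0,u_0)$ is admissible by \eqref{eq:u0}, and
$|\sigma-\pi/4|\le\eta/2$. Choose a smooth $h:W\to[0,\infty)$ with compact sublevel sets such
that this pair satisfies $q>-L_*\Lambda^h$. For $k=0,1,\dots$ put $V_k=\{|h-k|<1\}$. The sets
$V_k$ with $k$ of the same parity are disjoint.

All cut-off functions below are smooth and take values in $[0,1]$. Let $\chi=1$ on
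$[-\frac12,\frac12]$ with $\supp\chi\subset[-\frac23,\frac23]$, and let $\bar\chi=1$ on
$[-\frac34,\frac34]$ with $\supp\bar\chi\subset(-1,1)$.

We modify the pair in rounds. In a round we apply Lemma \ref{lm:step} with $V=V_k$, first for even
$k$ and then for odd $k$. The symbols $q,\sigma$ always refer to the current pair. Each compact
subset of $W$ will be affected only finitely many times, so the pair stays admissible. There are
countably many operations, and in each of them $r$ may be taken as small as we please. We may
therefore require that the parameters $r$ of all the waves be distinct powers of $2$, and that the
bounds on the terms $O(r)$ add up to at most $\eps_0^2$ in Step 2 and to at most $\eps^2$ in Step 3.

\smallskip
\emph{Step 2. Bounding $q$ from below.} Let $\omega=1$ on $[-3,-\frac18]$ with
$\supp\omega\subset[-4,-\frac1{10}]$, and let $\bar\omega=1$ on $[-5,-\frac1{20}]$ with
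$\supp\bar\omega\subset[-6,-\frac1{40}]$. In round $n=0,1,\dots$ we use the indices $k\ge n$. For
such $k$ put $L=L_*\Lambda^{k-n}$ and apply first a wave with
\[
a=A\chi(h-k)\,\omega(q/L),\qquad D=1,\qquad Q=4L,\qquad\eps=\eps_0/L,
\]
and immediately afterwards a pulse with $b=L\bar\chi(h-k)\,\bar\omega(q/L)$. (The pulses serve only
to obtain \eqref{eq:LM}.) At any point the total change of $\sigma$ is at most
\[
2\sum_{j\ge0}\frac{C_0\eps_0}{L_*\Lambda^j}=\frac\eta2,
\]
so $|\sigma-\pi/4|\le\eta$ throughout this step.

Fix a point with $h\ge n$ and put $M=L_*\Lambda^{h-n}$. We claim that if $q>-M$ there before round
$n$, then $q>-M/\Lambda$ after it. At most two indices $k$ act at the point, and for them
$M/2\le L\le2M$. By \eqref{eq:gain}, a wave adds to $q$ the quantity
$(1+q^2)\eps c(a)\cos\sigma\ge0$, with an error of at most $64C_0\eps_0^2L$. A pulse lowers $q$ by at
most $\eps_0^2L$. Together with the terms $O(r)$, these errors and losses amount to at most
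$C_1\eps_0^2M=c_1\eps_0M\le M/4$ in the round.

Take $k\ge n$ with $|h-k|\le1/2$, and consider the moment just before the corresponding wave. If
$q\ge-L/8$ at this moment, then $q\ge-M/2$ at the end of the round. Otherwise $-3L\le q<-L/8$, so
$a=A$ and
\[
(1+q^2)\eps c(a)\cos\sigma\ge\frac{L^2}{64}\cdot\frac{\eps_0}L\cdot\frac{A^2}4\cdot\frac13
\ge2c_1\eps_0M .
\]
Then $q>-(1-c_1\eps_0)M$ at the end of the round. This proves the claim.

By induction, $q>-L_*$ after round $\lfloor h\rfloor$. The only later operations that can act at the
point are those with $n=k=\lfloor h\rfloor+1$, for which $L=L_*$. Hence after all the rounds
\[
q>-2L_*\quad\text{and}\quad|\sigma-\pi/4|\le\eta\quad\text{on }W .
\]

\emph{Step 3. Making $q$ positive.} Choose $\mu\in(0,1/8)$ with $\arctan(2L_*)\le\pi/2-3\mu$. Put
$s_0=1-2\mu/\pi$ and
\[
\Theta_s=\arctan q+s\,g(\sigma),\qquad0\le s\le s_0 .
\]
At present $\Theta_{s_0}\ge2\mu$. Note that $\Theta_s>0$ implies $q>-\cot\mu$. Let $Q=2\cot\mu$. Let
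$\omega_1=1$ on $[-\cot\mu,1]$ with $\supp\omega_1\subset[-Q,Q]$, and let $\omega_2(\sigma)=1$ for
$|\sigma|\le\pi/4+3\eta$ and $\omega_2(\sigma)=0$ for $|\sigma|\ge\pi/4+4\eta$. For a large integer $J$ put
$s_j=s_0(1-j/J)$ and $\eps=24/(d_0A^2J)$. In round $j=0,\dots,J-1$ we apply, for every $k\ge0$, a wave
with these $\eps,Q$ and with
\[
a=A\chi(h-k)\,\omega_1(q)\,\omega_2(\sigma),\qquad D=1-s_jg'(\sigma)\in[d_0,D_0].
\]
By \eqref{eq:gain} and Taylor's formula, such a wave changes $\arctan q$ by $O(\eps)$, and
\[
\tilde\Theta_{s_j}=\Theta_{s_j}+D\eps c(a)\cos\sigma+O(\eps^2),
\]
with constants depending only on $\ell,\kappa$. We fix $J=J(\ell,\kappa)$ so large that
$C_0\eps\le\min(1/Q,\eta/2)$, that in one round the errors $O(\eps^2)$ add up to at most $\mu/J$, and
that in one round $\arctan q$ varies by at most $1/2$. A wave changes $\sigma$ only where
$|\sigma|\le\pi/4+4\eta$, so $|\partial_x\varphi|<\ell$ at all times.

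We show by induction that $\Theta_{s_j}\ge\mu(2-j/J)$ after $j$ rounds. Assume this for some $j<J$.
Then $\Theta_{s_j}\ge\mu(2-(j+1)/J)>0$ throughout round $j$. Replacing $s_j$ by $s_{j+1}$ at the end
of the round costs at most $g(\sigma)/J\le2/J$. Fix a point, take $k$ with $|h-k|\le1/2$, and consider
the moment just before the corresponding wave. If $q>1$, then $\arctan q>2\mu$ at the end of the round.
If $|\sigma|>\pi/4+3\eta$, then $g(\sigma)=0$ at the end of the round, so there is no cost. In the remaining
case $a=A$, and the cost is covered by $D\eps c(A)\cos\sigma\ge d_0\eps A^2/12=2/J$. This completes the
induction. For $j=J$ we get $\arctan q\ge\mu$, and hence $\partial_\bn u>0$.

\smallskip
\emph{Step 4. The H\"older and Lipschitz constants.} Enumerate all the waves by $i\ge1$. Let $r_i$,
$\psi_i$ and $S_i=\supp a$ correspond to the $i$-th of them. Extending $\psi_i$ by zero we put
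\[
\varphi=x-\psi_0+\sum_{i\ge1}\psi_i\quad\text{on }\R^2 .
\]
The series converges uniformly. Thus $\varphi$ is continuous, equals $x$ off $W$, and satisfies
$|\partial_x\varphi|<\ell$ on $W$. It follows that $\varphi$ is $\ell$-Lipschitz in $x$. Put
$\alpha_i(\tau)=\min(r_i/\sqrt\tau,\sqrt\tau/r_i)$. Since the $r_i$ are distinct powers of $2$, we have
$\sum_i\alpha_i\le4$. By \eqref{eq:psi},
\begin{equation}\label{eq:inc}
|\psi_i(t,x)-\psi_i(s,x)|\le10A|t-s|^{1/2}\alpha_i(|t-s|).
\end{equation}
So the H\"older constant of $\varphi$ in $t$ is at most $\kappa/2+40A\le\kappa$.

\smallskip
\emph{Step 5. The Lewis--Murray condition.} Fix $x$ and an interval $I$. For $S\subset\R^2$ write
$S^x=\{t:(t,x)\in S\}$. The function $\psi_0$ is bounded and Lipschitz, and the sum of those $\psi_i$ for
which $r_i^2\ge|I|$ has time derivative at most $10A|I|^{-1/2}$. Both contribute at most $C|I|$ to the double
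integral in \eqref{eq:LM}. Let $\Psi$ be the sum of the remaining $\psi_i$. By \eqref{eq:inc} and the
Cauchy--Schwarz inequality,
\[
\frac{|\Psi(t,x)-\Psi(s,x)|^2}{|t-s|^2}\le400A^2\sum_{r_i^2<|I|}
\frac{\alpha_i(|t-s|)}{|t-s|}\big(\mathbf 1_{S_i^x}(t)+\mathbf 1_{S_i^x}(s)\big).
\]
Since $\int_0^\infty\alpha_i(\tau)\,d\tau/\tau=4$, it suffices to prove that
\begin{equation}\label{eq:carl}
\sum_{r_i^2<|I|}|S_i^x\cap I|\le(2J+3\pi/\theta_0)|I| .
\end{equation}
A point lies in at most $2J$ of the sets $S_i$ from Step 3, which accounts for the first term.

Consider now a wave from Step 2, with parameter $L$. Let $b_i$ and $r_i'$ be the coefficient and the scale
of the pulse which follows it. On $S_i$ the wave changes $q$ by less than $L/20$, so $b_i=L$ in a
neighbourhood of the compact set $S_i$. We take $r_i'$ so small that $2\pi r_i'^2$ is less than both $r_i^2$
and the distance from $S_i$ to $\{b_i\ne L\}$. Put
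\[
E_i=\{(t,x):\ b_i(t,x)=L,\ \ t/r_i'^2\in[-\theta_0,\theta_0]+2\pi\mathbb Z\}.
\]
On $E_i$ we have $-6L\le q<0$ before the pulse and $q\ge1$ after it. In Step 2 the supports of $a$ and $b$ lie
in $\{q<0\}$. Hence for the rest of Step 2 the value of $q$ on $E_i$ changes only by the terms $O(r)$, and it
stays positive. It follows that the sets $E_i$ are pairwise disjoint.

Let $r_i^2<|I|$. Cover $S_i^x\cap I$ by those intervals $r_i'^2[(2j-1)\pi,(2j+1)\pi]$, $j\in\mathbb Z$, which
meet it. Each of them lies in the concentric interval $3I$, and the fraction $\theta_0/\pi$ of it lies in
$E_i^x$. Therefore $|S_i^x\cap I|\le(\pi/\theta_0)|E_i^x\cap3I|$. Summing over $i$ we get \eqref{eq:carl}.
\end{proof}

\section{Graphs with Lipschitz constant greater than one}\label{sec5}

In this section $\ell>1$ and $\kappa>0$ are arbitrary, and $\GG_*$ is the class of all
$\varphi\in\GG(\ell,\kappa)$ with $[\varphi]_*<\infty$. We use the coordinates $\nu=y-x$, $w=x+y$, in which
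$\LL=\partial_t+\partial_\nu^2+\partial_w^2$. The second condition in \eqref{eq:u0} says that
$\partial_wu_0>0$ when $\nu=0$.

\subsection{Explosion}

\begin{theorem}\label{th:expl}
There is $\varphi\in\GG_*\cap C^\infty(\R^2)$ such that $P_{0,z}(\zeta<\infty)>0$ for every $z=(x,y)$ with
$y\ge x$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:main} with $W=\R^2$, $F=0$, $\varrho=e^{-|t|}/2$ and
\[
u_0=e^{-t-2\nu}(2+\tanh w).
\]
Condition \eqref{eq:u0} holds because $|\tanh''|<1$. For $t\ge0$ we have $|u|\le10e^{-t}$ on
$\overline D_t$. By \eqref{eq:ito}, applied up to the exit times from large discs,
\[
0<u_0(0,z)=u(0,z)\le10e^{-t}+10P_{0,z}(\zeta\le t).
\]
It remains to let $t\to\infty$.
\end{proof}

\subsection{Non-existence}

Let $\beta$ be a real Brownian motion with variance $2t$, starting from $0$, and let $S(a)$ be its first
hitting time of $-a$.

\begin{lemma}\label{lm:G}
There are an open set $G\subset(0,\infty)$ and finite sets $\mathcal A_n\subset(0,1/n]$ such that
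$|G\cap(0,T)|\le T/2$ for all $T>0$, and
\[
P\big(s+S(a)\in G\text{ for some }a\in\mathcal A_n\big)\ge1-2/n,\qquad s\ge0,\ n\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal A_n$ have $k$ elements, where $(1-2^{-n-1})^k\le1/n$. The vector $(S(a))_{a\in\mathcal A_n}$
has a density. Hence, as $\lambda\to\infty$, the law of $(\lambda S(a))_{a\in\mathcal A_n}$ modulo
$\mathbb Z^k$ tends in total variation to the uniform law. (For a continuous density with compact support this
is convergence of Riemann sums, and the general case follows by approximation in $L^1$.) Choose $\lambda_n$
for which the distance is at most $1/n$. Let $G_n$ be the set of $t>0$ such that the fractional part of
$\lambda_nt$ exceeds $1-2^{-n-1}$. Then $G_n$ is open, $|G_n\cap(0,T)|\le2^{-n-1}T$, and
$G=\bigcup_nG_n$ has the required properties.
\end{proof}

\begin{theorem}\label{th:nonex}
There is $\varphi\in\GG_*$, with $\varphi(t,\cdot)\in C^\infty(\R)$ for every $t$, which has the following
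property. Let $z\in\overline D_0$, $T>0$, and let $U$ be an open disc which contains $z$ and meets
$\partial D_0$. Then there is no RBM above $\varphi$ starting from $(0,z)$ up to the time
$\tau=T\wedge\inf\{t:Z_t\notin U\}$. In particular, there is none on $[0,T]$.
\end{theorem}

\begin{proof}
Let $G$ be the set of Lemma \ref{lm:G}. We call its components gaps. They are bounded, and $0$ is not an
endpoint of a gap. Let $W=G\times\R$. For $t$ in a gap $(t_-,t_+)$ put $\delta=\min(t_+-t_-,1)$ and
\[
f=\erfc\Big(\frac\nu{2\sqrt{t_+-t}}\Big),\quad u_0=f^2+\delta w,\quad F=(\partial_\nu f)^2,\quad
\varrho=\delta\min(1,\sqrt{t_+-t}).
\]
Since $\LL f=0$, we have $\LL u_0=2F>F$. Let $\varphi,u$ be given by Theorem \ref{th:main}. Then
$\varphi(t,\cdot)$ is smooth for $t\in G$, $\varphi(t,x)=x$ for $t\notin G$, and $D_t\supset\{\nu>0\}$ for all
$t$. For $t$ in a gap we have, on $\overline D_t\cap\overline U$,
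\begin{equation}\label{eq:f}
0<f\le1+\delta,\qquad F\ge\frac{cf^2}{t_+-t},\qquad|u-f^2|\le C_U\delta ,
\end{equation}
where $c>0$ is absolute and $C_U$ depends only on $U$. The second inequality holds because
$\erfc\xi\le Ce^{-\xi^2}$ for $\xi\ge-1/2$. Suppose that $Z$ is an RBM up to $\tau$.

\smallskip
\emph{Step 1.} We claim that the following holds for all gaps with $\delta$ small enough, depending only on
$U$. Let $\tau'$ be a stopping time, and let $\Xi\in\FF_{\tau'}$ be an event on which $\tau'\in(t_-,t_+)$,
$\tau'<\tau$ and $\nu(Z_{\tau'})\le0$. Then
\begin{equation}\label{eq:sweep}
P(\Xi,\ \tau<t_+)\ge P(\Xi)/2 .
\end{equation}
By monotone convergence we may assume that on $\Xi$ the time $\tau'$ lies in a compact subinterval of the gap.
On $\Xi$ we have $f(\tau',Z_{\tau'})\ge1$. So by \eqref{eq:ito} and \eqref{eq:f}, for $t<t_+$ close to $t_+$,
\begin{align*}
(1-2C_U\delta)P(\Xi)&+cE\Big[\int_{\tau'}^{t\wedge\tau}\frac{f^2(r,Z_r)}{t_+-r}\,dr;\ \Xi\Big]\\
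&\le(1+\delta)^2P(\Xi,\ \tau<t_+)+E[f^2(t,Z_t);\ \Xi,\ t<\tau].
\end{align*}
The right-hand side is bounded, while $(t_+-r)^{-1}$ is not integrable at $t_+$. Hence the last term tends to
$0$ along some sequence $t\uparrow t_+$. This gives \eqref{eq:sweep}.

\smallskip
\emph{Step 2.} Let $\beta_t=\nu(z+B_t)$ and let $\tau_0$ be the first zero of $\beta$. Then $Z=z+B$ up to time
$\tau_0\wedge\tau$. Consider the event
\[
\Gamma=\{\tau_0<\tau,\ \tau_0\notin G,\ \tau_0\text{ is not the left endpoint of a gap}\}.
\]
It has positive probability. This is clear if $\nu(z)=0$. If $\nu(z)>0$, then the law of $\tau_0$, on the
event that $z+B$ stays in $U$ up to $\tau_0$, has an a.e.\ positive density on $(0,\infty)$, and
$|(0,T)\setminus G|>0$.

Among the first hitting times of the levels $-a$, $a\in\mathcal A_n$, by $\beta$, let $\tau_n$ be the earliest
one that belongs to $G$. Put $\tau_n=\infty$ if there is none. These are stopping times, and
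$\tau_n\to\tau_0$ in probability by Lemma \ref{lm:G} and the strong Markov property of $B$. Moreover,
$\nu(Z_{\tau_n})\le0$ on $\{\tau_n<\tau\}$. Indeed, otherwise let $t$ be the last zero of $\nu(Z)$ before
$\tau_n$. Then $K$ is constant on $[t,\tau_n]$, so $\nu(Z_{\tau_n})=\beta_{\tau_n}-\beta_t\le0$, a
contradiction.

Fix a small $\eps>0$. Let $\Gamma_n\in\FF_{\tau_n}$ be the part of $\Gamma$ on which $\tau_n<\tau$ and the gap
containing $\tau_n$ lies in $(\tau_0,\tau_0+\eps)$. On $\Gamma$ the complement of $G$ contains $\tau_0$ and
accumulates at $\tau_0$ from the right. Therefore $P(\Gamma_n)\to P(\Gamma)$. We apply \eqref{eq:sweep} to
$\Xi=\Gamma_n\cap\{\tau_n\in(t_-,t_+)\}$, sum over the gaps of length at most $\eps$, and let $n\to\infty$. We get
\[
P(\Gamma,\ \tau<\tau_0+\eps)\ge P(\Gamma)/2 .
\]
As $\eps\to0$ the left-hand side tends to $0$, because $\tau_0<\tau$ on $\Gamma$. This contradicts
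$P(\Gamma)>0$.
\end{proof}

\begin{remark}
By Lemma \ref{lm:closed}, the RBMs above the mollifications of this $\varphi$, started at time $0$, have no
subsequence converging in law in the space of continuous paths. Furthermore, Theorem \ref{th:nonex} involves
only the part of the boundary which lies in $\overline U$. Multiply $\varphi-x$ by a smooth cut-off function of
$x$, and close the boundary by a fixed smooth arc. The result is a bounded moving domain of Lewis--Murray type,
with $C^\infty$ sections, in which \eqref{eq:sk} has no weak solution for $s=0$ and $z\in U\cap\overline D_0$.
\end{remark}

\subsection{Non-uniqueness and discontinuity}

\begin{theorem}\label{th:corner}
There is $\varphi\in\GG_*$, even in $x$, smooth for $x\ne0$, and equal to $|x|$ for $x=0$ and for $|x|\ge2$,
such that:
\begin{enumerate}
\item[\rm(i)] from every $(s,z)$ with $z\in\overline D_s\setminus\{0\}$ there starts a unique RBM above
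$\varphi$, and it never visits $0$;
\item[\rm(ii)] for all small $T>0$ the function $z\mapsto E_{0,z}\tanh X_T$ has no limit at $z=0$;
\item[\rm(iii)] there are two RBMs above $\varphi$ which start from $(0,0)$ and have different laws.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ell'\in(1,\ell)$ and $\eps=\min(1/100,(\ell-\ell')/3)$. Let $\alpha(z)$ be the angle between $z$ and the
positive $y$-axis. Apply Theorem \ref{th:main}, with $\ell'$ in place of $\ell$, to
\[
W=\R\times(0,\infty),\qquad u_0=\alpha^2+\frac{|z|}{100},\qquad F=|z|^{-2},\qquad\varrho=\eps\min(x^2,1).
\]
Here $\LL u_0=|z|^{-2}+(200|z|)^{-1}$, so \eqref{eq:u0} holds. Denote the result by $(\varphi_1,u)$. Let $\chi$ be
an even cut-off function with $\chi=1$ on $[-1,1]$, $\supp\chi\subset[-2,2]$ and $|\chi'|\le3/2$. For
$\rho\in(0,1)$ let $N_\rho$ be a smooth even $1$-Lipschitz function equal to $|x|$ for $|x|\ge\rho/2$. Put
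\[
\varphi=|x|+\chi(x)\big(\varphi_1(t,|x|)-|x|\big),\qquad
\varphi^\rho=N_\rho(x)+(1-\chi(2x/\rho))(\varphi-|x|).
\]
These functions belong to $\GG(\ell,\kappa)$, and $[\varphi^\rho]_*\le[\varphi]_*\le[\varphi_1]_*$. The function
$\varphi^\rho$ is smooth, \eqref{eq:small} applies to it, and outside the disc $\{|z|<2\rho\}$ it determines the
same domain as $\varphi$.

Extend $u$ evenly in $x$. On $\overline D_t\cap\{0<|z|\le1\}$ the extension is smooth, since it equals $u_0$ near
the axis, and it satisfies $\LL u\ge|z|^{-2}$ and $\partial_\bn u\ge0$. On this set $y\ge0.99|x|$. Hence
$y\ge|z|/2$, $\alpha^2\le0.63$ and
\begin{equation}\label{eq:bounds}
|u-\alpha^2|\le0.02,\qquad-0.02\le u\le0.65 .
\end{equation}

(i) Let $0<|z|<1$, and let $\tau$ be the limit of the exit times of $Z$ from the annuli $\{1/n<|z|<1\}$. By
\eqref{eq:ito} and \eqref{eq:bounds},
\begin{equation}\label{eq:occ}
E_{s,z}(\tau-s)\le E_{s,z}\int_s^\tau|Z_t|^{-2}\,dt\le1 .
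\end{equation}
Thus $\int_s^\tau Y_t^{-2}\,dt<\infty$ a.s. For $t<\tau$, It\^o's formula gives
\[
\log Y_t\ge\log y+\int_s^tY_r^{-1}\,dB^d_r-\frac12\int_s^tY_r^{-2}\,dr .
\]
So $Y$ is bounded away from $0$ on $[s,\tau)$, and $|Z_\tau|=1$. Outside $\{|z|<1/4\}$ the process is an RBM above
$\varphi^{1/8}$. By \eqref{eq:small} it cannot explode there, nor cross the annulus $\{1/2<|z|<1\}$ infinitely
often in finite time. Now (i) follows from the strong Markov property.

We also note that for every $a\in(0,1)$ and $T>0$,
\begin{equation}\label{eq:unif}
\lim_{\delta\to0}\ \sup_{0\le s\le T,\ z\ne0}P_{s,z}\Big(\sup_{s\le t\le s+\delta}|Z_t-z|\ge a\Big)=0 .
\end{equation}
Indeed, a path which moves by $a$ must move by $a/8$ after its first entrance to $\{|z|\ge a/4\}$. While doing so it
is an RBM above $\varphi^{a/16}$, and \eqref{eq:small} applies.

(ii) Start $Z$ at time $0$ from $z_x=(x,x)$, where $0<x<1/2$. Now let $\tau$ be the exit time from the half-disc
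$\{x>0,\ |z|<1\}$. We have $u(0,z_x)\ge\pi^2/16>0.61$. By \eqref{eq:ito} and \eqref{eq:bounds}, the inequality
$u(T\wedge\tau,Z_{T\wedge\tau})\ge0.3$ holds with probability at least $0.31/0.35>0.88$. It implies
$\alpha^2\ge0.28>(\pi/6)^2$. Hence for every $T>0$,
\begin{equation}\label{eq:side}
P_{0,z_x}\big(X_{T\wedge\tau}\ge\tfrac12|Z_{T\wedge\tau}|>0\big)\ge0.88 .
\end{equation}
Also $Y_T\ge B^d_T$ and $P(B^d_T\ge\sqrt T/2)>0.3$. So with probability at least $0.18$, either $T<\tau$ and
$X_T\ge\sqrt T/4$, or $\tau\le T$ and $X_\tau\ge1/2$. By \eqref{eq:unif}, if $T\le1$ is small, then in the second
case $X\ge1/4$ on $[\tau,T]$ with conditional probability at least $1/2$. By the strong Markov property and symmetry,
paths which meet the axis $\{x=0\}$ before time $T$ contribute nothing to $E_{0,z_x}\tanh X_T$. Therefore
\begin{equation}\label{eq:jump}
E_{0,(x,x)}\tanh X_T=-E_{0,(-x,x)}\tanh X_T\ge0.09\tanh(\sqrt T/4),\qquad0<x<\tfrac12 .
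\end{equation}

(iii) By \eqref{eq:unif} and the strong Markov property, the laws $P_{0,z_x}$ are tight. By Lemma \ref{lm:closed}, a
limit point $P$ as $x\to0$ is the law of an RBM starting from $(0,0)$. So is its mirror image $P'$ in the axis. Let
$\mathcal E$ be the set of paths for which there is $t\le10$ with $X_t\ge1/2$ and $X\ge0$ on $[0,t]$. By
\eqref{eq:side} with $T=10$ and by \eqref{eq:occ}, $P_{0,z_x}(\mathcal E)\ge0.78$. Since $\mathcal E$ is closed,
$P(\mathcal E)\ge0.78$. But $\mathcal E$ is disjoint from its mirror image, so $P'(\mathcal E)\le0.22$.
\end{proof}

\begin{corollary}
For $\ell>1$ the estimate of Theorem \ref{th:hol} fails, even if $C(\rho/R)^\alpha$ is replaced by an arbitrary
modulus of continuity which depends on $\ell$, $\kappa$ and an upper bound for $[\varphi]_*$.
\end{corollary}

\begin{proof}
Let $T$ be as in \eqref{eq:jump}. Let $v^\rho$ be the bounded solution of \eqref{eq:neu} above the smooth graph
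$\varphi^\rho$, with $f(x,y)=\tanh x$. Then $|v^\rho|\le1$ and $[\varphi^\rho]_*\le[\varphi]_*$. The RBMs above
$\varphi^\rho$ and $\varphi$ agree until they enter $\{|z|\le2\rho\}$. By Theorem \ref{th:corner}(i),
$v^\rho(0,z)\to E_{0,z}\tanh X_T$ as $\rho\to0$, for every $z\in\overline D_0\setminus\{0\}$. By \eqref{eq:jump} the
functions $v^\rho(0,\cdot)$ have no common modulus of continuity.
\end{proof}

\begin{remark}
If $d\ge3$ and $\varphi$ depends only on $t$ and $x_1$, then $(X^1,Y)$ is a planar RBM and the other coordinates are
free Brownian motions. Hence explosion, non-existence on $[0,T]$, non-uniqueness in law and discontinuity occur for
every $\ell>1$ in every dimension $d\ge2$.
\end{remark}

\end{document}
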